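\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb}
\def\C{\mathbb{C}}
\def\CP{\mathbb{CP}}
\def\dbar{\bar{\partial}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{\rm\bfseries{Remark}}[section]

\title[Cables and the classification of symplectic manifolds]{Cables of symplectic hypersurfaces and the classification of symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
A symplectic hypersurface with Weinstein complement gives rise to
hypersurfaces of higher degree through an explicit cabling operation. We
prove, in every dimension, that cables of large degree are isotopic to
Donaldson's hypersurfaces, together with the Weinstein structures on their
complements. Induction on the dimension then gives Fermat equations for
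Donaldson's hypersurfaces, and a bijection between closed integral
symplectic manifolds and towers of Weinstein handlebodies taken up to
Weinstein homotopy and cabling.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed symplectic manifold $(X^{2n},\omega)$ and a Hermitian line
bundle $L\to X$ with a unitary connection $\nabla$ of curvature $-i\omega$.
Such a bundle exists exactly when the class $\frac1{2\pi}[\omega]$ is
integral. We write $L^k$ for its tensor powers.

Donaldson \cite{D1} proved that for $k\gg0$ some sections of $L^k$ vanish
along symplectic hypersurfaces, and Giroux \cite{Gi} showed that the
complements of these hypersurfaces are Weinstein manifolds. Repeating the
construction inside the hypersurface produces a flag
$\Sigma_0\subset\dots\subset\Sigma_n=X$, so that $X$ is assembled from $n$
Weinstein handlebodies. In \cite{A2}, Auroux equipped such a flag with
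Lefschetz pencils and maps to $\CP^2$, and thereby encoded $X$ by words in
braid groups and in a symmetric group. His aim was to turn the
classification of symplectic manifolds into a problem about data of this
kind.

These results provide the existence half of a classification. The uniqueness
statements which accompany them \cite{A1,D2,A2} apply only to structures that
satisfy Donaldson's estimates, in a degree $k$ which is large but
unspecified. The descriptions of symplectic manifolds that one can write down
have small degree and satisfy no estimates. To compare two of them, one needs
an explicit operation which raises the degree, and a theorem saying that it
turns every description into Donaldson's.

For pencils and branched coverings in dimension four, Auroux and Katzarkov
\cite{AK} found a degree doubling formula, following work of Smith
\cite{Sm}, and asked whether such a theorem holds \cite[\S1.2]{AK}. Gompf
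conjectured a statement of the same type for hyperpencils in all dimensions
\cite[Conjecture 1.5]{Go}. For contact manifolds, the corresponding result
is the uniqueness half of the Giroux correspondence. Breen, Honda and Huang
\cite{BHH} proved it in all dimensions, along with its analogue for Lefschetz
fibrations on Weinstein domains.
\medskip

We prove such a theorem for closed symplectic manifolds of every dimension,
taking flags of hypersurfaces as the descriptions. Let $\Sigma=\{s=0\}$ be
\emph{any} symplectic hypersurface dual to $c_1(L)$ whose complement is
Weinstein. Given a section $\tau$ of $L^k$ over $\Sigma$, the equation
$s^k+\epsilon\tau=0$ defines a cyclic branched cover of $\Sigma$, embedded in
a tubular neighborhood of $\Sigma$. We call it a \emph{cable}. Our main result,
Theorem 3.1, says that if $k$ is large and $\tau$ is Donaldson's section over
$\Sigma$, then the cable is isotopic to Donaldson's hypersurface in $X$.
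Moreover the isotopy respects the Weinstein structures on the complements.

This statement lends itself to induction on the dimension. If
$s_n,\dots,s_1$ cut out any flag of such hypersurfaces, then Donaldson's
hypersurface of large degree $k$ is isotopic to the Fermat hypersurface
$$s_n^k+\epsilon_n\Bigl(s_{n-1}^k+\epsilon_{n-1}\bigl(\dots+\epsilon_2
(s_1^k+\epsilon_1)\bigr)\Bigr)=0$$
(Theorem 4.1). Any two flags in $X$ become isotopic after $n$ cablings
(Theorem 4.2). Hence two towers of Weinstein handlebodies describe the same
closed symplectic manifold if and only if they are related by handle moves
and cabling (Theorem 4.3). We do not compute the effect of cabling on
monodromy words, so the questions of \cite{AK} and \cite{Go} are answered here
for flags, and not in their original forms.
\medskip

The isotopy is found in the pencil $\sigma+Ms^k$, where $\sigma$ is a
Donaldson section and $M$ goes from $0$ to $\infty$. The usual estimates do
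not apply to this pencil, because $s^k$ varies at least $k^{1/2}$ times faster
than $\sigma$ away from its critical points, and $M$ is unbounded. However,
the derivative of $s^k$ vanishes on a fixed field of complex hyperplanes
$\xi$. Wherever $\partial\sigma|_\xi$ is not small, all members of the pencil
are therefore under control at once. The remaining region surrounds a curve.
There we make both sections \emph{exactly} holomorphic, by changing the
almost-complex structure and the connection.

Several ingredients come from earlier work. Transversality along a contact
distribution is the method of Ibort, Mart\'inez-Torres and Presas \cite{IMP}
and of Giroux and Mohsen (see \cite{Mo}). Its use by Giroux and Pardon
\cite{GP}, to construct Lefschetz fibrations on Stein domains, is the closest
precedent for our argument. Making a section holomorphic near isolated points
goes back to \cite{D2}, and the link between holomorphic sections and
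Weinstein structures is taken from \cite{Gi}.

Section 2 introduces polarizations and their cables. Section 3 proves the
main theorem. Section 4 carries out the induction on the dimension.

\section{Polarizations and their cables}

\subsection{Polarizations}

Given an almost-complex structure $J$, we denote by $\partial$ and $\dbar$ the
complex linear and antilinear parts of $\nabla$. A section $s$ is
\emph{holomorphic} if $\dbar s=0$; the structure $J$ need not be integrable.
Where $s\ne0$ we put $\gamma_s=\nabla s/s$. The following notion is a variant
of Biran's \cite{Bi}.

\begin{defn}
A \emph{polarization} of degree $d\ge1$ is a pair $(J,s)$, where $J$ is tamed
by $\omega$ and $s$ is a holomorphic section of $L^d$ transverse to $0$. An
\emph{isotopy} is a smooth path of polarizations.
\end{defn}

The zero set $\Sigma$ of $s$ is a symplectic hypersurface. We usually omit
$J$ from the notation, and we may assume that $d=1$ by replacing $L$ with
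$L^d$. Over $W=X-\Sigma$, write
$$\gamma_s=-d\phi-i\lambda .$$
Then $\phi=-\log|s|$ is an exhausting function, $d\lambda=\omega$, and the
equation $\dbar s=0$ reads $\lambda=-d\phi\circ J$. The Liouville field $Z$
therefore satisfies $d\phi(Z)=\omega(Z,JZ)$, so it is gradient-like for
$\phi$.

We shall often change the connection slightly. Suppose that
$\nabla'=\nabla+ia$, where $a$ is a real $1$-form and $da$ is $C^0$-small. The
horizontal lift of Moser's vector field for the forms $\omega-u\,da$,
$u\in[0,1]$, integrates to an automorphism of $L$ which carries $\nabla'$ to
$\nabla$ and depends continuously on $a$. Using it, we regard polarizations for
$\nabla'$ as polarizations for $\nabla$. The same argument shows that
$(X,L,\nabla)$ is determined up to isomorphism by $(X,\omega,c_1(L))$.

In particular, we may perturb $\phi$ on a compact subset of $W$ and redefine
$\lambda=-d\phi\circ J$. This makes $\phi$ a Morse function, or a generic
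family in the case of an isotopy. Thus a polarization gives $W$ a Weinstein
structure, and an isotopy gives a Weinstein homotopy (see \cite{CE} for these
notions).

Call the zeros of $\nabla s$ the \emph{critical points} of $s$. Say that $s$
is \emph{positive} at a point if $\nabla s$ is onto, its kernel $K$ is
symplectic, and $\nabla s$ preserves orientation on the symplectic orthogonal
$K^\omega$. This condition is open. It holds when $\nabla s\ne0$ and
$|\dbar s|\ll|\partial s|$ for a tame $J$.

\begin{lem}
Let $s$ be transverse to $0$, positive away from its critical points, and
holomorphic for a tame structure $J$ defined near them. Then the germ of $J$
extends to a polarization $(J,s)$, uniquely up to isotopy. The same holds for
compact families. If the germ is compatible with $\omega$, the extension can
be chosen compatible.
\end{lem}

\begin{proof}
At a point where $s$ is positive, a structure making $\nabla s$ complex linear
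is block triangular for the splitting $K\oplus K^\omega$, and its block on
$K^\omega$ is prescribed. Scaling the off-diagonal block to $0$ preserves
tameness. So the tame solutions retract onto the contractible space of tame
structures on $K$. The compatible solutions correspond to the compatible
structures on $K$. In both cases we are extending a section of a bundle with
contractible fibers.
\end{proof}

\subsection{Donaldson's polarizations}

Let $J$ be compatible with $\omega$, with associated metric $g$. Norms and
distances are measured with $g_k=kg$ unless stated otherwise, and constants
are independent of $k$. A sequence of sections $\sigma$ of $L^k$ is
\emph{asymptotically holomorphic} if $\sigma=O(1)$ in $C^2$ and
$\dbar\sigma=O(k^{-1/2})$ in $C^1$. It is \emph{uniformly transverse} if
$|\sigma|+|\partial\sigma|\ge\eta$ everywhere, for some $\eta>0$.

\begin{thm}[Donaldson \cite{D1}, Auroux \cite{A1}]
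Asymptotically holomorphic, uniformly transverse sequences exist. Two such
sequences, for compatible structures $J_0$ and $J_1$, are joined for $k\gg0$
by paths of sections which are asymptotically holomorphic for a path $J_u$
and uniformly transverse, with constants independent of $u$.
\end{thm}

We turn such a section into a polarization by a variant of Giroux's argument
\cite{Gi}, which modifies the connection instead of the section. Choose a
cut-off function $\chi$ vanishing near $0$ and equal to $1$ on
$[\eta/3,\infty)$. Replace the connection on $L^k$ by $\nabla+ia$, where the
real $1$-form $a$ is defined by
\begin{equation}\label{recipe}
(ia)^{0,1}=-\chi(|\sigma|)\,\dbar\sigma/\sigma .
\end{equation}
Since $a=O(k^{-1/2})$ in $C^1$, the symplectic form changes by a $C^0$-small
amount. Now $\sigma$ is holomorphic where $|\sigma|\ge\eta/3$, and it is
positive where $|\sigma|\le\eta/2$. By Lemma 2.1 it is a polarization.

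This construction is continuous in all the data. It applies equally well if
$J$ and $\nabla$ are first changed by $O(k^{-1/2})$ in $C^1$. By Theorem 2.2,
the isotopy class that it produces for $k\gg0$ does not depend on any choices.
We call this class \emph{Donaldson's polarization} and denote it by $D_k(X)$.
When $\dim X=0$, it is the class of the nowhere vanishing sections.

\subsection{Cables}

Let $p:E\to\Sigma$ be the line bundle $L|_\Sigma$, with its connection
$\nabla_\Sigma$ and tautological section $t$ of $p^*E$. Define the $1$-form
$\theta$ on $E-\Sigma$ by $p^*\nabla_\Sigma\,t=(d\log|t|+i\theta)\,t$. The
\emph{standard model} near the zero section is
\begin{equation}\label{model}
\begin{gathered}
L=p^*E,\qquad \nabla=p^*\nabla_\Sigma-\tfrac i2|t|^2\theta,\qquad
s=e^{-|t|^2/4}\,t,\\
\omega=p^*\omega_\Sigma+d(\tfrac12|t|^2\theta).
\end{gathered}
\end{equation}
A tame or compatible structure $J_\Sigma$ lifts to a structure of the same
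kind, for which $p$ is holomorphic and $d\log|t|+i\theta$ has type $(1,0)$.
We have $\gamma_s=(1-\frac12|t|^2)(d\log|t|+i\theta)$, so $s$ is holomorphic. A
section $\tau$ of $L^k$ over $\Sigma$ extends to
$$\hat\tau=e^{-k|t|^2/4}\,p^*\tau,\qquad\text{with}\quad
\dbar\hat\tau=e^{-k|t|^2/4}\,p^*\dbar\tau .$$

\begin{lem}
Every polarization of degree $1$ is isotopic, by a change near $\Sigma$ which
fixes $\Sigma$, to one given near $\Sigma$ by \eqref{model}. This can be done
in compact families, and the result is unique up to isotopy among such
polarizations.
\end{lem}

\begin{proof}
Along $\Sigma$, the map $\nabla s$ from the symplectic normal bundle to $E$ is
a symplectic isomorphism multiplied by a positive function $f$. By the
symplectic neighborhood theorem, this isomorphism is the derivative of an
identification with the model, and such identifications form a contractible
space. The two line bundles have the same curvature and agree over $\Sigma$,
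so radial parallel transport identifies their connections. If $s'$ denotes the
model section, then $s=fs'+O(|t|^2)$. Interpolate between $s$ and $s'$ on a
thin neighborhood of $\Sigma$, using a cut-off function whose derivative is
much smaller than $1/|t|$. The derivative of the resulting section stays close
to a positive multiple of $\nabla s'$, so Lemma 2.1 applies. All these steps
work with parameters.
\end{proof}

\begin{defn}
Let $s$ be a polarization of degree $1$ which is standard near $\Sigma$, and
let $\tau$ be a polarization of $\Sigma$ of degree $k\ge2$. The \emph{cable of
$s$ along $\tau$} is the section
$$S=s^k+\epsilon\,\beta(|t|)\,\hat\tau,$$
where $\beta$ is a cut-off function supported in the model and equal to $1$
near $\Sigma$, and $\epsilon>0$ is small. If $s$ has degree $d$, we apply this
definition to $L^d$; the degree of $\tau$ is then a multiple of $d$.
\end{defn}

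Where $\beta=1$, the section $S$ is holomorphic for the lift of the structure
$J_\Sigma$ which comes with $\tau$. Where $\beta=0$, it equals $s^k$. In
between it is positive and non-zero for small $\epsilon$, because $s^k$ is. Its
zero set $\{t^k=-\epsilon\tau\}$ is cut out transversely, and is the $k$-fold
cyclic cover of $\Sigma$ branched along $\{\tau=0\}$. So $S$ is a polarization
of degree $k$. Its isotopy class depends only on those of $s$ and $\tau$.

\begin{rem}
The complement of the cable is obtained from a Weinstein domain for $W$ by
attaching a Weinstein cobordism which depends only on $(\Sigma,\tau)$. Its
handles can be read off from the function
$\frac k4|t|^2-\log|t^k+\epsilon\tau|$. For $k\ge3$ the critical points are
given by $\nabla\tau=0$ and $(2-|t|^2)\,t^k=\epsilon|t|^2\tau$. Each handle of
index $j$ in $\Sigma-\{\tau=0\}$ thus contributes one handle of index $j$, at
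$t=0$, and $k$ handles of index $j+1$.
\end{rem}

\section{Cables of large degree}

\begin{thm}
Let $s$ be any polarization of $X$, of degree $d$ and with zero set $\Sigma$.
For all sufficiently large multiples $k$ of $d$, the cable of $s$ along
$D_k(\Sigma)$ is isotopic to $D_k(X)$.
\end{thm}

\begin{proof}
We may assume that $d=1$, that $s$ is standard near $\Sigma$, and that $\phi$
is a Morse function. On a very small ball around each critical point $c$, use
a cut-off function to replace $J$ by the constant structure $J(c)$, and $\phi$
by its quadratic Taylor polynomial. Since $d\phi(c)=0$, this changes
$\omega=-d(d\phi\circ J)$ by a $C^0$-small amount, and it creates no new
critical points. So we may assume that $X$ is a flat K\"ahler manifold near
the critical points. By Lemma 2.1 we may also assume that $J$ is compatible,
and that near $\Sigma$ it is lifted from a compatible $J_\Sigma$. None of
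these isotopies affects the isotopy class of the cable.

Let $H_j$ be the union of the closed balls of $g$-radius $j\rho$ around the
critical points. Here $\rho$ is fixed, and so small that $H_7$ lies in the flat
region and away from the model \eqref{model}. Outside $H_1$ we have
$|\nabla s|\ge ck^{-1/2}$, and hence
\begin{equation}\label{fast}
|k\gamma_s|\ge ck^{1/2}\qquad\text{outside } H_1\cup\Sigma .
\end{equation}
The complex hyperplane field $\xi=\mathrm{Ker}\,\nabla s$ is smooth outside
$H_1$, does not depend on $k$, and equals $T\Sigma$ along $\Sigma$. For a
section $\sigma$ of $L^k$ we put
$$v(\sigma)=(\sigma,\partial\sigma|_\xi),\qquad
h(\sigma)=\det(\partial^2\sigma|_\xi).$$
Here $\partial^2\sigma$ is the symmetric complex bilinear part of
$\nabla\nabla\sigma$, and the determinant is taken in a unitary frame.
\medskip

{\bf Step 1.} We find $\eta>0$ and, for $k\gg0$, sections $\sigma$ such that
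$\sigma=O(1)$ and $\dbar\sigma=O(k^{-1/2})$ in every $C^m$ norm,
$\dbar\sigma=0$ on $H_4$, and

$(a)$ $|\sigma|+|\partial\sigma|\ge\eta$ on $X$;

$(b)$ $|v(\sigma)|\ge\eta$ on $\Sigma$;

$(c)$ $|v(\sigma)|+|h(\sigma)|\ge\eta$ outside $H_1$.

For $q\in X$, consider the localized sections $\sigma_{q,\alpha}=z^\alpha
\sigma_q$ of \cite{D1}, for $|\alpha|\le2$. Here $z$ denotes rescaled Darboux
coordinates centered at $q$, and $\sigma_q$ is a truncated Gaussian. At
distance $D$ from $q$, each derivative of $\sigma_{q,\alpha}$ is
$O(e^{-cD^2})$, and each derivative of $\dbar\sigma_{q,\alpha}$ is
$O(k^{-1/2}e^{-cD^2})$. Over the unit ball $B_q$, the jets
$(\sigma,\partial\sigma,\partial^2\sigma)$ of these sections form a uniformly
non-degenerate frame. If $q\in H_5$ we use the exactly holomorphic Gaussians
of the flat metric, truncated outside $H_6$. Otherwise we truncate so that the
sections vanish on $H_4$. In both cases they are holomorphic on $H_4$.

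Let $q$ range over a maximal $1$-separated subset of $X$, and put
$\sigma=\sum w_{q,\alpha}\sigma_{q,\alpha}$. The coefficients are independent
random variables, uniformly distributed in the unit disc. The required upper
bounds hold for all values of the coefficients.

To obtain $(a)$--$(c)$ we use the local lemma of Erd\H{o}s and Lov\'asz
\cite{EL}, in place of Donaldson's globalization argument. It concerns a
finite set of events, each of probability at most $P$, and each independent of
the collection of all but $N\ge1$ of the others. If $4PN\le1$, then with
positive probability none of the events occurs.

Let $\sigma^{(q)}$ be the part of the sum involving the points within distance
$R$ of $q$. Let $A_q$ be the event that $\sigma^{(q)}$ violates one of
$(a)$--$(c)$, with $2\eta$ in place of $\eta$, at some point of $B_q$. We can
take $N=O(R^{2n})$.

At a given point of $B_q$, the jet of $\sigma^{(q)}$ is bounded and has
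bounded probability density, uniformly in $R$. So the three left-hand sides
are $O(\eta)$ with probabilities
$$O(\eta^{2n+2}),\qquad O(\eta^{2n}),\qquad O(\eta^{2n+2/(n-1)})$$
respectively. For the last estimate, note that $\det(A+zI)$ is a monic
polynomial of degree $n-1$ in $z$; when $n=1$ we have $h=1$ and $(c)$ is
automatic. The three left-hand sides are uniformly Lipschitz. Testing them on
$\eta$-dense subsets of $B_q$ and $B_q\cap\Sigma$, with $O(\eta^{-2n})$ and
$O(\eta^{2-2n})$ elements, we get $P=O(\eta^\kappa)$ for some $\kappa>0$. The
local lemma therefore applies with $\eta=cR^{-2n/\kappa}$. Over $B_q$, the
difference $\sigma-\sigma^{(q)}$ is $O(e^{-cR^2})$ in $C^2$. For a large fixed
$R$ it changes the left-hand sides by less than $\eta$, and $(a)$--$(c)$
follow.

By $(a)$, the section $\sigma$ represents $D_k(X)$. By $(b)$, its restriction
$\tau=\sigma|_\Sigma$ represents $D_k(\Sigma)$.
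\medskip

{\bf Step 2.} We make $\sigma$ holomorphic near the zeros of $v=v(\sigma)$.

Choose a unitary frame whose first $n-1$ vectors span $\xi$, and denote the
corresponding components of $\partial\sigma$ and $\partial^2\sigma$ by
subscripts. Outside $H_1$, the derivative $\nabla v$ agrees up to
$O(|v|+k^{-1/2})$ with the complex linear map
$$\begin{pmatrix}0&\sigma_n\\ (\sigma_{ij})_{i,j<n}&(\sigma_{in})_{i<n}
\end{pmatrix},$$
whose determinant is $\pm\sigma_n\,h(\sigma)$. By $(a)$ and $(c)$, it follows
that $\nabla v$ has a uniformly bounded inverse wherever $|v|$ is small enough.
By the inverse function theorem, the zeros of $v$ outside $H_1$ are uniformly
separated. Moreover, for each $r>0$, the norm $|v|$ is uniformly bounded below
outside $H_2$ and the $r$-balls around these zeros. By $(b)$, the zeros lie at
distance at least some $\delta>0$ from $\Sigma$. We fix $r$ much smaller than
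$\delta$ and than the separation.

Let $x$ be a zero of $v$ outside $H_3$. Put $e=\sigma_x$, the Gaussian
centered at $x$, and $\mu=|k\gamma_s(x)|\ge ck^{1/2}$. On $B(x,4r)$ define
$$\zeta=\mu^{-1}\log(s^k/e),\qquad d\zeta=\mu^{-1}(k\gamma_s-\gamma_e).$$
Since the ball is at distance at least $\delta/2$ from $\Sigma$, all derivatives
of $d\zeta$ are bounded. Also $|d\zeta(x)|=1+o(1)$, and
$\dbar\zeta=O(\mu^{-1}k^{-1/2})$ in every $C^m$ norm. Complete $\zeta$ by
rescaled Darboux coordinates $z_2,\dots,z_n$ whose differentials at $x$ are of
type $(1,0)$ and orthogonal to $\partial\zeta$. For small $r$ this gives a
nearly isometric chart.

Let $\psi$ be a cut-off function supported in $B(x,4r)$ and equal to $1$ on
$B(x,3r)$. Define $J_1$ by declaring that
$$\partial\zeta+\psi\,\dbar\zeta,\qquad \partial z_j+\psi\,\dbar z_j\quad
(2\le j\le n)$$
span its $(1,0)$-forms. Then $J_1-J=O(k^{-1/2})$, and $J_1$ is integrable on
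$B(x,3r)$. Modulo the $(1,0)$-forms of $J_1$, we have
$$k\gamma_s=\mu\,d\zeta+\gamma_e\equiv\mu(1-\psi)\,\dbar\zeta+\gamma_e ,$$
and the $(0,1)$-part of the right-hand side is $O(k^{-1/2})$. A change of
$O(k^{-1/2})$ in the connection on $L^k$, supported in $B(x,4r)$, therefore
makes $s$ holomorphic for $J_1$. Call the new connection $\nabla_1$.

Over $B(x,3r)$, the section $e=e^{-\mu\zeta}s^k$ is now holomorphic too. Write
$\sigma=fe$. The function $f$ satisfies $\dbar f=O(k^{-1/2})$ in the chart
$(\zeta,z_2,\dots,z_n)$. Solving the $\dbar$-equation on a ball, we find a
holomorphic function which differs from $f$ by $O(k^{-1/2})$ over $B(x,2r)$.
After patching, we obtain a section $\sigma_1$ which is holomorphic near the
closed ball of radius $r$. All of these estimates hold in every $C^m$ norm.

We perform this modification at every zero of $v$ outside $H_3$. The result is
a triple $(J_1,\nabla_1,\sigma_1)$, which agrees with $(J,\nabla,\sigma)$ near
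$\Sigma$ and near $H_2$, and for which $s$ is holomorphic everywhere. Let
$\Omega$ be the union of $H_2$ and of the closed $r$-balls around all zeros of
$v$ outside $H_1$. The balls which we have not modified lie in $H_4$. Hence, for
some constant $0<\eta'<\eta/4$ and for the new data,
\begin{equation}\label{dich}
\begin{gathered}
J_1\text{ is integrable and }\sigma_1\text{ is holomorphic near }\Omega,\\
|v(\sigma_1)|\ge\eta'\text{ outside }\Omega .
\end{gathered}
\end{equation}

{\bf Step 3.} We make $\sigma_1$ holomorphic wherever it is not small, while
keeping $s$ holomorphic. We describe the construction for $(J,\nabla)$, since
it will be used again in Step 5. It works in the same way for
$(J_1,\nabla_1)$.

Outside $H_1$, let $\Lambda$ be the orthogonal complement of $\nabla s$ in the
bundle of $(1,0)$-forms. Let $a$ be a real $1$-form which vanishes on $H_2$ and
is $O(k^{-1/2})$ in $C^1$. Denote by $\nabla^a$ the connection $\nabla+ia$ on
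$L^k$, that is, $\nabla+ia/k$ on $L$. Let $J^a$ be the structure whose
$(1,0)$-forms are spanned by $\Lambda$ and $\nabla^as$; it extends by $J$ over
$H_1$. Then $J^a-J=O(k^{-1})$ in $C^1$, the curvature form of $\nabla^a$ tames
$J^a$, and $s$ is holomorphic for $(J^a,\nabla^a)$.

Now let $\sigma'$ be asymptotically holomorphic. We claim that, over the set
where $|\sigma'|$ exceeds a given positive constant, there is a unique small
form $a=a(\sigma')$ for which $\sigma'$ is holomorphic as well. Indeed, the
form
$$\vartheta=\nabla s-\tfrac1k\,s\,\gamma_{\sigma'}$$
is smooth, even along $\Sigma$, and does not depend on the connection. The two
sections are holomorphic if and only if $\vartheta$ and $\gamma_{\sigma'}+ia$
are both of type $(1,0)$. The first condition forces the $(1,0)$-forms to be
spanned by $\Lambda$ and $\vartheta$. This defines an almost-complex structure,
which differs from $J$ by $O(k^{-1})$ in $C^1$ because
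$\vartheta^{0,1}=O(k^{-3/2})$ and $|\vartheta|\ge ck^{-1/2}$. The second
condition then determines the real form $a$, and $a=O(k^{-1/2})$ in $C^1$.
Since $\nabla^as=\vartheta+\frac1ks(\gamma_{\sigma'}+ia)$ is of type $(1,0)$,
the structure we have defined is $J^a$. This proves the claim. Note that
$a(\sigma')$ vanishes wherever $\sigma'$ was already holomorphic.

Fix a cut-off function $\chi'$ vanishing near $0$ and equal to $1$ on
$[\eta'/3,\infty)$. Apply the construction to $(J_1,\nabla_1)$ with
$a=\chi'(|\sigma_1|)\,a(\sigma_1)$, and call the result $(J_2,\nabla_2)$.
Nothing changes near $\Omega$. Put $\xi_2=\mathrm{Ker}\,\nabla_2s$. By
\eqref{dich}, for $k\gg0$ and with respect to $(J_2,\nabla_2)$:
\begin{equation}\label{key}
\begin{gathered}
\dbar s=0\text{ everywhere},\qquad \dbar\sigma_1=O(k^{-1/2}),\\
\text{and }\ |\partial\sigma_1|_{\xi_2}|\ge\eta'/2\ \text{ on the support of }
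\dbar\sigma_1 .
\end{gathered}
\end{equation}

{\bf Step 4.} We show that $S_M=\sigma_1+Ms^k$ is a polarization for
$\nabla_2$, for all but finitely many $M\in\C$.

The derivative of $s^k$ vanishes on $\xi_2$. So \eqref{key} gives, on the support
of $\dbar S_M=\dbar\sigma_1$,
$$|\partial S_M|\ge\eta'/2\gg|\dbar S_M|,$$
whatever the value of $M$. Hence $S_M$ is holomorphic near its critical points
and positive elsewhere. By Lemma 2.1, it only remains to check transversality.

Suppose that $S_M$ and $\nabla_2S_M$ both vanish at a point outside $\Omega$.
Then $\nabla_2\sigma_1$ vanishes on $\xi_2$ there, so $|\sigma_1|\ge\eta'/2$ by
\eqref{dich}. It follows that $s\ne0$ and $\gamma_{\sigma_1}=k\gamma_s$ at this
point. The left-hand side is $O(1)$, which contradicts \eqref{fast}. Near
$\Omega$, the quotient $\sigma_1/s^k$ is a holomorphic function on a complex
manifold, so it has finitely many critical values over the compact set
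$\Omega$. The section $S_M$ is transverse to $0$ unless $-M$ is one of these
values.

By $(a)$, the value $M=0$ is not exceptional. We claim that $S_0$ represents
$D_k(X)$. Join $(J,\nabla,\sigma)$ to $(J_2,\nabla_2,\sigma_1)$ by a path of
size $O(k^{-1/2})$, and apply \eqref{recipe} along this path, with a cut-off
function supported in $[\eta'/3,\infty)$. This gives an isotopy starting at
$D_k(X)$. At the other end \eqref{recipe} changes nothing, because $\sigma_1$ is
already holomorphic where $|\sigma_1|\ge\eta'/3$.

Now move $M$ from $0$ to $1/\epsilon$, avoiding the exceptional values, and
rescale the section. We conclude that $D_k(X)$ is isotopic to the polarization
$s^k+\epsilon\sigma_1$ for $\nabla_2$, for all small $\epsilon>0$.
\medskip

{\bf Step 5.} We identify this polarization with the cable. From now on $k$ is
fixed, and we use the notation of Step 3 for the original data $(J,\nabla)$.
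Let $K=\{x\in\Sigma:|\tau(x)|\ge\eta/2\}$. Call a pair $(a,\sigma')$
\emph{admissible} if

(i) $a=O(k^{-1/2})$ in $C^1$, and $\sigma'$ is asymptotically holomorphic with
$\sigma'|_\Sigma=\tau$;

(ii) $a=0$ and $\dbar\sigma'=0$ on $H_2$;

(iii) $a=a(\sigma')$ on a neighborhood of $K$ in $X$.

For such a pair, $S=s^k+\epsilon\sigma'$ is a polarization for $\nabla^a$ when
$\epsilon$ is small, uniformly in compact families. To see this, we divide $X$
into four regions.

Near $K$, the section $S$ is holomorphic for $(J^a,\nabla^a)$, and it is
transverse to $0$ by \eqref{fast}, as in Step 4. Near the closure of
$\Sigma-K$ we have $|\partial\tau|\ge\eta/2$ by $(b)$. Restricting
$\nabla^aS$ to $\mathrm{Ker}\,\nabla^as$ then gives
$|\partial S|\ge\epsilon\eta/3\gg|\dbar S|$. On $H_2$, the section $S$ is
holomorphic and non-zero. On the remaining compact set, $s^k$ is positive and
non-zero, hence so is $S$ for small $\epsilon$. So Lemma 2.1 applies.

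Any two admissible pairs are joined by a path of admissible pairs. Indeed, we
can interpolate linearly between the two sections and take
$a=\chi'(|\sigma'|)\,a(\sigma')$ along the way. For a fixed section, the
admissible forms $a$ make up a convex set.

If we write $\nabla_2=\nabla^a$, then $(a,\sigma_1)$ is admissible, and
$J_2=J^a$ near $\Sigma$ and near $H_2$. So this pair gives the polarization
obtained in Step 4.

Another admissible pair is obtained as follows. Let $a_\Sigma$ be the form on
$\Sigma$ which \eqref{recipe} associates to $\tau$, and put
$$\sigma_0=\beta(|t|)\,\hat\tau,\qquad
a_0=\beta(|t|)\,(1-\tfrac12|t|^2)\,p^*a_\Sigma .$$
Conditions (i) and (ii) are clear. Where $\beta=1$, the pair
$(J^{a_0},\nabla^{a_0})$ is the standard model \eqref{model} built on the
corrected connection over $\Sigma$. In this model $\hat\tau$ is holomorphic near
$K$, so (iii) follows from the uniqueness of $a(\sigma_0)$. The corresponding
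polarization $s^k+\epsilon\beta\hat\tau$ is, by definition, the cable of $s$
along $\tau$ for the connection $\nabla^{a_0}$.

Finally, each connection $\nabla^{ua_0}$, $u\in[0,1]$, is standard near
$\Sigma$ and admits $s$ as a polarization. Transport $\tau$ by Moser's isotopy
of $\Sigma$ and form the cable for each $u$. This joins our last polarization
to the cable of $s$ along $D_k(\Sigma)$ for the original connection.
\end{proof}

\begin{cor}
Any two polarizations of $X$ have isotopic cables. In particular, up to
Weinstein homotopy, their complements are subdomains of a common Weinstein
domain. If $X$ is projective and $\omega$ is a K\"ahler form, then every
polarization has a cable which is symplectically isotopic to a smooth
algebraic hypersurface.
\end{cor}

\begin{proof}
The first two statements follow from Theorem 3.1 and Remark 2.1. In the
K\"ahler case, $D_k(X)$ is represented by holomorphic sections \cite{D1}.
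\end{proof}

\begin{rem}
Some hypothesis on the complement is necessary. Auroux found disconnected
symplectic hypersurfaces dual to multiples of the symplectic class in the
standard torus $T^4$ (see \cite{Gi}). All their cables are disconnected,
whereas Donaldson's hypersurfaces are connected.
\end{rem}

\section{Flags and induction on the dimension}

\begin{defn}
A \emph{flag} in $X$ is a sequence $\Phi=(s_n,\dots,s_1)$ with the following
property. Put $\Sigma_n=X$. Then each $s_r$ is a polarization of $\Sigma_r$, of
some degree $d_r$, and $\Sigma_{r-1}$ is its zero set.
\end{defn}

Flags exist by \S2.2. The submanifolds in the complete linear systems of
\cite[\S5]{A2} also give examples, by the same construction. In a general flag
the degrees may be as small as $1$, and no estimate is assumed.

By Lemma 2.3 we may take each $s_r$ to be standard near $\Sigma_{r-1}$. Let $k$
be a common multiple of the degrees, with $k\ge2d_r$ for all $r$. Define
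polarizations $F_r$ of $\Sigma_r$, of degree $k$, by taking for $F_0$ any
nowhere vanishing section over the finite set $\Sigma_0$, and letting $F_r$ be
the cable of $s_r$ along $F_{r-1}$:
$$F_r=s_r^{k/d_r}+\epsilon_r\,\beta\,\hat F_{r-1}.$$
When all the $d_r$ equal $1$, the section $F_n$ is the Fermat expression of the
introduction.

\begin{thm}
For any flag in $X$ and all sufficiently large common multiples $k$ of its
degrees, $F_n$ is isotopic to $D_k(X)$.
\end{thm}

\begin{proof}
We show by induction on $r$ that $F_r$ is isotopic to $D_k(\Sigma_r)$. This is
clear for $r=0$. If it holds for $r-1$, then $F_r$ is isotopic to the cable of
$s_r$ along $D_k(\Sigma_{r-1})$, and Theorem 3.1 applies.
\end{proof}

The same sections define a new flag. In the standard model around
$\Sigma_{r-1}$, the hypersurface $\{F_r=0\}$ is an almost-complex submanifold.
The restriction of $s_r$ to it is holomorphic, and it vanishes transversely
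along the ramification locus $\{F_{r-1}=0\}\subset\Sigma_{r-1}$. So this
restriction is a polarization.

\begin{defn}
The \emph{$k$-cable} of $\Phi=(s_n,\dots,s_1)$ is the flag
$$C_k\Phi=(F_n,\,s_n,\,s_{n-1},\dots,s_2),$$
where $s_r$ is restricted to $\{F_r=0\}$. Its submanifolds are
$$X\supset\{F_n=0\}\supset\{F_{n-1}=0\}\supset\dots\supset\{F_1=0\}.$$
\end{defn}

By Lemma 2.3, the isotopy class of $C_k\Phi$ depends only on that of $\Phi$.

\begin{thm}
Let $\Phi$ and $\Phi'$ be any two flags in $X$. For sufficiently divisible
integers $0\ll k_1\ll\dots\ll k_n$, the flags $C_{k_n}\cdots C_{k_1}\Phi$ and
$C_{k_n}\cdots C_{k_1}\Phi'$ are isotopic.
\end{thm}

\begin{proof}
Suppose that the first $j$ terms of two flags are isotopic, where $0\le j<n$.
We show that the first $j+1$ terms of their $k$-cables are isotopic, for every
large common multiple $k$ of their degrees. The theorem follows by applying
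this $n$ times.

Moser's argument identifies the members of a family of symplectic
submanifolds, together with their line bundles and connections. So an isotopy
of the first $j$ terms extends to the whole flag, and we may assume that
$s_r=s'_r$ for all $r>n-j$. The two flags then share the submanifold
$\Sigma_{n-j}$. By Theorem 4.1, the sections $F_{n-j}$ and $F'_{n-j}$ are both
isotopic to $D_k(\Sigma_{n-j})$. The first $j+1$ terms of $C_k\Phi$ are
$(F_n,s_n,\dots,s_{n-j+1})$. They are constructed continuously from $F_{n-j}$
and from the sections $s_r$ with $r>n-j$. An isotopy from $F_{n-j}$ to
$F'_{n-j}$ therefore induces the isotopy that we want.
\end{proof}

We can now remove all reference to the ambient manifold. Given $\Sigma_{r-1}$,
the manifold $\Sigma_r$ is recovered by gluing two pieces. One is the disc
bundle \eqref{model} for $L^{d_r}$. The other is a Weinstein domain $W_r$,
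suitably rescaled, whose contact boundary is identified with the circle bundle
of $L^{d_r}$ over $\Sigma_{r-1}$. This gluing also recovers $L^{d_r}$ over
$\Sigma_r$; if $d_r>1$ we record its root $L$ as well. We call the data
$(\Sigma_0;W_1,\dots,W_n)$, together with the gluing maps and the roots, a
\emph{tower}. A \emph{homotopy} of towers is a one-parameter family of such data.
On each $W_r$ it is a Weinstein homotopy, hence a sequence of isotopies, handle
slides, and creations or cancellations of handles \cite{CE}.

By \S2.1, a flag determines a tower up to homotopy, and isotopic flags give
homotopic towers. Conversely, every tower is homotopic to one which comes from
a flag. Indeed, a Weinstein structure can be deformed near its critical points
so that $\lambda=-d\phi\circ J$ there, with $J$ integrable and compatible
\cite[Proposition 12.12]{CE}. The section with $\gamma_s=-d\phi-i\lambda$ is then
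holomorphic near its critical points and positive elsewhere, so Lemma 2.1
applies.

Thus cabling can be viewed as a move on towers, and the move is explicit. The
new top domain is $W_n$ with the handles of Remark 2.1 attached. For
$2\le r\le n$, the new domain in dimension $2r-2$ is a $(k/d_r)$-fold cyclic
cover of the domain obtained in the same way from $W_{r-1}$.

\begin{thm}
Building a manifold from a tower induces a bijection between

\emph{(i)} towers $(\Sigma_0;W_1,\dots,W_n)$, up to isomorphism, homotopy and
cabling, and

\emph{(ii)} closed symplectic manifolds $(X^{2n},\omega)$ with an integral lift
of $\frac1{2\pi}[\omega]$, up to symplectomorphisms preserving the lift.

More precisely, two towers build the same manifold if and only if, after $n$
suitable cablings, they are related by an isomorphism and a homotopy.
\end{thm}

\begin{proof}
Cabling does not change the manifold. A homotopy of towers gives a family of
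cohomologous symplectic forms, so by Moser's theorem it does not change the
manifold either. The map is therefore well defined, and it is onto because
flags exist. Suppose that two towers build the same manifold with the same
lift. By \S2.1 the two line bundles with connection are isomorphic. The towers
are thus homotopic to those of two flags for a single $(X,L,\nabla)$, and
Theorem 4.2 concludes the proof.
\end{proof}

\begin{rem}
Each $W_r$ can be presented as a Lefschetz fibration over the disc \cite{GP},
that is, by a word in Dehn twists. By \cite{BHH}, Weinstein homotopy is
generated by deformations, Hurwitz moves, cyclic permutations and stabilizations
of such words. In these terms, Theorem 4.3 says that cabling is the only
further move needed to pass from Weinstein domains to closed symplectic
manifolds. It does not give a formula for the effect of cabling on the braid
words of \cite{A2}. Such a formula would be a higher-dimensional counterpart of
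the degree doubling formula of \cite{AK}.
\end{rem}

\begin{thebibliography}{BHH}

\bibitem[A1]{A1} D. Auroux, \emph{Asymptotically holomorphic families of
symplectic submanifolds}, Geom. Funct. Anal. \textbf{7} (1997), 971--995.

\bibitem[A2]{A2} D. Auroux, \emph{Symplectic maps to projective spaces and
symplectic invariants}, Turkish J. Math. \textbf{25} (2001), 1--42.

\bibitem[AK]{AK} D. Auroux, L. Katzarkov, \emph{A degree doubling formula for
braid monodromies and Lefschetz pencils}, Pure Appl. Math. Q. \textbf{4}
(2008); arXiv:math/0605001.

\bibitem[Bi]{Bi} P. Biran, \emph{Lagrangian barriers and symplectic
embeddings}, Geom. Funct. Anal. \textbf{11} (2001), 407--464.

\bibitem[BHH]{BHH} J. Breen, K. Honda, Y. Huang, \emph{The Giroux
correspondence in arbitrary dimensions}, arXiv:2307.02317.

\bibitem[CE]{CE} K. Cieliebak, Y. Eliashberg, \emph{From Stein to Weinstein and
back}, Amer. Math. Soc. Colloq. Publ. \textbf{59}, 2012.

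\bibitem[D1]{D1} S. K. Donaldson, \emph{Symplectic submanifolds and
almost-complex geometry}, J. Differential Geom. \textbf{44} (1996), 666--705.

\bibitem[D2]{D2} S. K. Donaldson, \emph{Lefschetz pencils on symplectic
manifolds}, J. Differential Geom. \textbf{53} (1999), 205--236.

\bibitem[EL]{EL} P. Erd\H{o}s, L. Lov\'asz, \emph{Problems and results on
$3$-chromatic hypergraphs and some related questions}, Infinite and finite
sets, North-Holland, 1975, 609--627.

\bibitem[Gi]{Gi} E. Giroux, \emph{Remarks on Donaldson's symplectic
submanifolds}, Pure Appl. Math. Q. \textbf{13} (2017); arXiv:1803.05929.

\bibitem[GP]{GP} E. Giroux, J. Pardon, \emph{Existence of Lefschetz fibrations
on Stein and Weinstein domains}, Geom. Topol. \textbf{21} (2017), 963--997.

\bibitem[Go]{Go} R. E. Gompf, \emph{Toward a topological characterization of
symplectic manifolds}, J. Symplectic Geom. \textbf{2} (2004), 177--206.

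\bibitem[IMP]{IMP} A. Ibort, D. Mart\'inez-Torres, F. Presas, \emph{On the
construction of contact submanifolds with prescribed topology}, J.
Differential Geom. \textbf{56} (2000), 235--283.

\bibitem[Mo]{Mo} J.-P. Mohsen, \emph{Transversalit\'e quantitative en
g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces}, Ann. Fac. Sci.
Toulouse Math. \textbf{28} (2019).

\bibitem[Sm]{Sm} I. Smith, \emph{Lefschetz pencils and divisors in moduli
space}, Geom. Topol. \textbf{5} (2001), 579--608.

\end{thebibliography}

\end{document}
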